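# The critical temperature of the Ising–Kac model in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the critical inverse temperature of the Ising model with interaction range $1/\gamma$ on $\mathbb Z^2$ and $\mathbb Z^3$, up to an error of the order of the critical window. Reflection positivity is not assumed. We also prove that the near-critical Gibbs measures on the three-dimensional torus converge to the $\Phi^4_3$ measure, for every value of the mass.

## 1. Results

Let $d\in\{2,3\}$. Let $\mathfrak K\ge0$ be a compactly supported function on $\mathbb R^d$, invariant under permutations and reflections of the coordinates, with $\int\mathfrak K=1$ and $\int|x|^2\mathfrak K=2d$. Assume that it is Lipschitz, or a multiple of the indicator of a ball or cube. Put $J(x)=c_\gamma\mathfrak K(\gamma x)1_{x\ne0}$ on $\mathbb Z^d$, normalised by $\sum J=1$.

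The Ising–Kac model has Boltzmann weight
$$\exp\Big(\frac\beta2\sum_{x,y}J(x-y)\sigma_x\sigma_y+h\sum_x\sigma_x\Big).$$
Let $\beta_c(\gamma)$ be the threshold for spontaneous magnetisation on $\mathbb Z^d$. Define
$$\delta=\gamma^{d/(4-d)},\qquad 
\beta_*=\begin{cases}1+\dfrac{\gamma^2}{2\pi}\log\dfrac1\gamma,&d=2,\\[2mm] 1+\displaystyle\sum_{j\ge2}J^{*j}(0)-\dfrac{\gamma^6}{8\pi^2}\log\dfrac1\gamma,&d=3.\end{cases}$$
The series is of order $\gamma^3$. The critical window has width $\delta^2$, which is $\gamma^2$ for $d=2$ and $\gamma^6$ for $d=3$.

**Theorem 1.** There is $C$ such that $|\beta_c(\gamma)-\beta_*|\le C\delta^2$ for all small $\gamma$.

For the second result take $d=3$, $h=0$ and the torus of side $n=2\lfloor\gamma^{-4}\rfloor+1$. Put $Y_x=\sum_yJ(x-y)\sigma_y$ and $\varepsilon=2/n$. Let $X_\gamma$ be the function on $(\mathbb R/2\mathbb Z)^3$ equal to $\delta^{-1}Y_x$ on the lattice cell of $\varepsilon x$. Write $\mathscr C^\eta$ for the separable Hölder–Besov space.

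**Theorem 2.** Let $A\in\mathbb R$ and $\eta<-1/2$.

(a) If $\beta\le\beta_*+A\gamma^6$, the laws of $X_\gamma$ are tight in $\mathscr C^\eta$ as $\gamma\to0$.

(b) For the kernels and temperatures $\beta=1+\gamma^6(\mathfrak C_\gamma+A)$ of [GMW], recalled in Section 7, these laws converge to the $\Phi^4_3$ measure with mass parameter $A$.

### Previous results

For $d=2$, Cassandro, Marra and Presutti [CMP] proved a lower bound $\beta_c\ge1+(c^\star-o(1))\gamma^2\log\gamma^{-1}$. Cassandro and Presutti [CP] and Bovier and Zahradník [BZ] proved that $\beta_c\to1$. The bound in [BZ] is $\beta_c\le1+\gamma^\kappa$, with an exponent $\kappa<1/7$. As noted there, an upper bound corresponding to [CMP] was available only in a special reflection-positive case. I know of no later matching bound for general kernels in $d=2$ or $3$.

For $d>4$ it is known that $\beta_c=1+O(\gamma^d)$; see [DMPS]. Expansions of the form in Theorem 1 were predicted by perturbation theory [PRV].

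The Glauber dynamics converges to the dynamical $\Phi^4_d$ model, by Mourrat and Weber [MW] for $d=2$ and by Grazieschi, Matetski and Weber [GMW] for $d=3$. Hairer and Iberti [HI] proved convergence of the Gibbs measures for $d=2$. Theorem 2 gives the three-dimensional case. Theorem 1 shows that the infinite-volume phase transition takes place in the window where these limits are taken. We do not prove that $(\beta_c-\beta_*)/\delta^2$ converges.

### Method

The idea of [HI] is to obtain equilibrium information from invariance under the Glauber dynamics, whose drift contains a cubic damping term. We use this in Section 7, where stationarity identifies the limit; it also resembles the step in Section 4 where stationarity and the cubic expansion of the drift locate the window. Their pathwise estimate is specific to two dimensions. We replace it by correlation inequalities, which give a static form of the damping (Lemma 4).

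The main step is long-range order (Section 6). We compute the energy of a box in two ways. The comparison forces the rescaled field to have a deterministic modulus and a square-integrable gradient, so it cannot change sign.

### Notation

Constants $c,C$ do not depend on $\gamma$, which is small, or on the volume. Norms of lattice functions refer to counting measure. We use that $J\le C\gamma^d$, that $J$ has range at most $C/\gamma$, and that for $k\in[-\pi,\pi]^d$
$$1-|\hat J(k)|\ge c\min(1,|k|^2/\gamma^2),\qquad 1-\hat J(k)=\varsigma|k|^2/\gamma^2+O(|k|^4/\gamma^4),\tag{1}$$
with $\varsigma=1+O(\gamma)$. The first bound holds because $J\ge c\gamma^d$ on some cube of side $c/\gamma$. The second is Taylor's formula.

## 2. Correlation inequalities

We use Griffiths' inequalities freely. We also use two other classical facts.

* **GHS inequality** [GHS]. For $h\ge0$, $\langle\sigma_x\rangle$ is concave in $h$, and $\langle\sigma_x;\sigma_u\sigma_v\rangle\le\langle\sigma_u\rangle\langle\sigma_x;\sigma_v\rangle+\langle\sigma_v\rangle\langle\sigma_x;\sigma_u\rangle$.
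* **Newman's inequality** [N]. At $h=0$, $\langle\sigma_y\prod_{i=1}^{2j+1}\sigma_{x_i}\rangle\le\sum_i\langle\sigma_y\sigma_{x_i}\rangle\langle\prod_{l\ne i}\sigma_{x_l}\rangle$.

Consider a finite zero-field ferromagnet with coupling matrix $K$ and two-point function $G=G[K]$. Let $G^{\setminus S}$ be the two-point function after deleting the vertices of $S$, taken to be zero if an argument lies in $S$. Let $U_4$ be the fourth joint cumulant.

**Lemma 1.**

(a) If $0\le K'\le K$, then $G[K]\le G[K']+G[K'](K-K')G[K]$ entrywise.

(b) $0\le G_{xy}-G^{\setminus S}_{xy}\le\sum_{v\in S}G_{xv}G_{vy}$.

(c) For each vertex $o$ there is a random set $\mathcal C\ni o$ with
$$G_{xy}-G_{xo}G_{oy}=\mathbb E\,G^{\setminus\mathcal C}_{xy},\quad \mathbb P(v\in\mathcal C)=G_{ov}^2,\quad \mathbb P(v,v'\in\mathcal C)\le2G_{ov}G_{vv'}G_{v'o}.$$

(d) With sums over ordered pairs,
$$G_{xy}-G^{\setminus S}_{xy}\ge\sum_{v\in S}G_{xv}G_{vy}-\sum_{\substack{v,v'\in S\\v\ne v'}}G_{xv}G_{vv'}G_{v'y}-\sum_{v\in S}\sum_{v'\ne v}G_{vv'}^2G_{xv'}G_{v'y}.$$

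(e) Let $T=\sum_v\prod_{i=1}^4G_{x_iv}$. Then $0\le-U_4(x_1,\dots,x_4)\le2T$. Moreover, summing over the three pairings $ij|kl$,
$$-U_4\ge2T-2\sum_{ij|kl}\sum_{v\ne v'}G_{x_iv}G_{x_jv}G_{vv'}^2G_{v'x_k}G_{v'x_l}.$$

Parts (a)–(c) and the tree bound are known; see [A, ADC, DMPS]. The last inequality is an Ising version of the second skeleton inequality of [BFS].

*Proof.* We use random currents and the switching lemma [A]. The *mass* of a set of pairs of currents is its weight divided by the two sourceless partition functions.

(a) Split each edge into parallel edges of strengths $K'$ and $K-K'$. Take $n_1$ with sources $x,y$ on the full graph, and $n_2$ sourceless on the $K'$-graph. By switching, $G[K]_{xy}-G[K']_{xy}$ is the mass of pairs that do not connect $x$ to $y$ in the $K'$-graph.

By parity, $n_1$ is then positive on an extra edge $uv$ with $u$ connected to $x$ in the $K'$-graph. Remove one unit of current there, at the cost of a factor at most $(K-K')_{uv}$. Switching the sources $x,u$ to $n_2$ gives (a).

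Now let $\mathsf M^{zw}$ be the mass on pairs with $\partial n_1=\emptyset$ and $\partial n_2=\{z\}\triangle\{w\}$. Let $\mathcal C$ be the cluster of $z$ in $n_1+n_2$. Then
$$\mathsf M^{zw}(v\in\mathcal C)=G_{zv}G_{vw},\qquad -U_4(x,y,z,w)=2\mathsf M^{zw}\big[G_{xy}-G_{xy}^{\setminus\mathcal C}\big].\tag{2}$$
The first identity is switching. For the second, $-U_4/2$ is the mass of pairs with sources $\{x,y\}$ and $\{z,w\}$ that connect $x$ to $z$ [A]. Condition on $\mathcal C$ on the complementary event.

(b) We may assume $x,y\notin S$. Switch with a sourceless current on the complement of $S$. This shows that $G^{\setminus S}_{xy}$ is at least the normalised weight of currents with sources $x,y$ that do not connect $x$ to $S$. Those connecting $x$ to a given $v$ have normalised weight at most $\mathsf M^{xy}(v\in\mathcal C)$.

(c) Take $z=w=o$ in (2), and note that $U_4(x,y,o,o)=-2G_{xo}G_{oy}$. This gives the two identities.

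Next, switch at $v$ and condition on the cluster of $v'$. This gives
$$\mathsf M^{zw}(v,v'\in\mathcal C)=G_{zv}G_{vw}-\mathsf M^{v'v'}\big[G^{\setminus\mathcal C}_{zv}G^{\setminus\mathcal C}_{vw}\big].$$
For $0\le a'\le a$ and $0\le b'\le b$ we have $ab-a'b'\le(a-a')b+a(b-b')$. The first identity in (c) therefore yields
$$\mathsf M^{zw}(v,v'\in\mathcal C)\le G_{zv}G_{vv'}G_{v'w}+G_{zv'}G_{v'v}G_{vw},\tag{3}$$
which completes (c).

(d) Combine (c) with (b) applied in the graph without $o$:
$$G_{xy}-G_{xo}G_{oy}\ge G^{\setminus\{o\}}_{xy}-\sum_{v\ne o}G_{ov}^2G_{xv}G_{vy}.$$
This is (d) for a single vertex. In general, delete the vertices $v_1,v_2,\dots$ of $S$ one at a time, and apply the single-vertex case at each step. By (b), the main term at step $i$ is at least
$$G_{xv_i}G_{v_iy}-\sum_{j<i}\big(G_{xv_j}G_{v_jv_i}G_{v_iy}+G_{xv_i}G_{v_iv_j}G_{v_jy}\big).$$
Sum over $i$.

(e) Insert (b) and (d) into (2), and use (3). ∎

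Representing a field $h\ge0$ by an extra vertex $o$, part (c) gives a random set $S$ with
$$\langle\sigma_x;\sigma_y\rangle_h=\mathbb E\,G^{\setminus S}_{xy},\quad\mathbb P(v\in S)=\langle\sigma_v\rangle_h^2,\quad\mathbb P(v,v'\in S)\le2\langle\sigma_v\rangle_h\langle\sigma_v\sigma_{v'}\rangle_h\langle\sigma_{v'}\rangle_h.\tag{4}$$
Here $G$ is the zero-field two-point function.

## 3. The two-point function below the window

Put $L=1/(\gamma\delta)$, so that $L^{-d}=\delta^4$. In Sections 3–5 we work on a torus of any side $n\ge L$, and $|x|$ is the torus distance. Define
$$G(x)=\langle\sigma_0\sigma_x\rangle,\quad\chi=\sum G,\quad H=J*G,\quad P=H/\chi,\quad Q=G^21_{x\neq0},$$
$$b=\|H\|_2^2,\quad B=(G*H)(0),\quad\xi=\sqrt\chi/\gamma,\quad g=\chi^2\xi^{-d}=(\delta^2\chi)^{2-d/2}.$$
As $\beta$ increases, $\chi$ increases from $1$ to $n^d\ge\delta^{-4}$. Let $\beta_0$ be the first value at which $g=c_0$, where $c_0\le1$ is a small constant fixed in the next proof. Thus $\chi(\beta_0)\asymp\delta^{-2}$.

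**Lemma 2.** We have $\beta_0\le3/2$, and the following hold for $\beta\le\beta_0$.

(i) $\max(B,\|Q\|_1)\le3b\le Cg\le1/12$.

(ii) $|\hat P-p_0|\le Cg$, where $p_0=\hat J/(1+(\chi-1)(1-\hat J))$.

(iii) $\sum|x|^3H\le C\chi\xi^3$ and $\|H\|_\infty\le C\delta$.

(iv) If $p\ge1$, $\theta\in[0,2]$ and $p(d-2)<d+\theta$, then $\sum|x|^\theta H^p\le C_{p,\theta}\,\delta^{2p-4}L^\theta$.

(v) For $1/\chi(\beta_0)\le t\le1$, let $\beta(t)$ be the point where $\chi=1/t$. Then $1\le-\beta'(t)\le2$ and $\beta_0-\beta(t)=t+O(\delta\sqrt t)$.

*Proof.* As in [DMPS], we follow the flow in $\beta$. The tree bound gives
$$H*H-B\,H*G\le\partial_\beta H\le H*H,\qquad(1-B)\chi^2\le\partial_\beta\chi\le\chi^2.\tag{5}$$
Lemma 1(a) with $K'=0$ gives $G\le1_0+\beta H$, where $1_0$ is the indicator of the origin. Since $J\le H$ and $J(0)=0$, it follows that $H(0)\le\beta b$, $B\le2\beta b$ and $\|Q\|_1\le\beta^2b$.

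Splitting the frequencies at $|k|=\gamma$ and using (1) gives
$$n^{-d}\sum_kp_0(k)^2\le C\xi^{-d}\qquad\text{whenever }1\le\chi\le\delta^{-2}.\tag{6}$$
Indeed $|p_0|\le C/(1+\xi^2|k|^2)$ in the first region and $|p_0|\le C|\hat J|/\chi$ in the second.

Work on the maximal interval $[0,\bar\beta]\subset[0,\beta_0]$ on which $\beta\le3/2$ and $b\le2C_0g$. The constant $C_0$ is chosen below, and $c_0$ is then taken small in terms of $C_0$. In particular $B\le1/10$.

Use $s=\log\chi$ as the variable. For $k\ne0$ put $w=1-\hat P(k)>0$. Sum (5) against $1-\cos(k\cdot x)$. The term $H*H$ contributes $\chi^2w(2-w)$, and $H*G\le H+\beta H*H$ contributes at most $4\chi^2w$. Hence
$$\partial_s\log w=1-w+O(B),\qquad\text{that is,}\qquad\partial_s(1/w)=1-(1+O(B))/w.$$
This equation is linear in $1/w$, and $\int_0^sB\le CC_0g$. Solving it gives
$$w=e^{O(C_0g)}(1-p_0).\tag{7}$$

For small $c_0$, (6) and (7) show that $|\hat P|\le1/10$ outside a fraction $C\xi^{-d}$ of the frequencies. So
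$$\partial_\beta b\le2\chi^3n^{-d}\sum_k|\hat P|^3\le2\chi\,(b/10+Cg).$$
Therefore $\partial_sb\le b/4+C_1g$, and $b\le C_1g$ at $s=0$, with $C_1$ independent of $C_0$. Since $\partial_sg\ge g/2$, we get $b\le4C_1g$. Also $\beta\le10/9$ by (5). Taking $C_0=4C_1$ shows that $\bar\beta=\beta_0$, and proves (i) and (ii). Integrating (5), with $B\le C\delta/\sqrt t$, proves (v).

By (7), $w(k)\le C\xi^2|k|^2$. Taking $k=2\pi e_i/n$ gives $\sum|x|^2P\le C\xi^2$. For $M_3=\sum|x|^3H$, (5) then gives $\partial_sM_3\le\frac{20}9M_3+C\chi\xi^3$. Since $\chi\xi^3\propto e^{5s/2}$ and $20/9<5/2$, the first bound in (iii) follows.

Finally, $H\le J+\int_0^\beta H*H\,d\beta'$, with $d\beta'\le2\,ds/\chi$. We have
$$\|H*H\|_\infty\le Cg,\qquad\sum|x|^\theta(H*H)^p\le Cg^{p-1}\chi^2\xi^\theta.$$
The first bound gives $\|H\|_\infty\le C\gamma^3$ for $d=3$, and $\|H\|_\infty\le C\gamma^2\log\gamma^{-1}$ for $d=2$. The second gives (iv) by Minkowski's inequality, because $g^{p-1}\chi^{2-p}\xi^\theta$ is proportional to the positive power $\chi^{(d+\theta-p(d-2))/2}$. ∎

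## 4. Stationarity locates the window

**Proposition 3.** Uniformly in $n\ge L$, we have $\beta_0=\beta_*+O(\delta^2)$.

*Proof.* Take $\beta=\beta_0$ and put $\tau=\langle Y_0^2\rangle=(J*H)(0)\le C\delta$.

**The stationarity equation.** The Glauber generator satisfies $\mathcal L\sigma_x=-\sigma_x+\tanh\beta Y_x$. The identity $\langle\mathcal L(\sigma_0\sigma_y)\rangle=0$ for $y\neq0$, together with symmetry, gives
$$G(y)=\alpha1_0(y)+\langle\sigma_y\tanh\beta Y_0\rangle,\qquad\alpha=1-\langle\tanh^2\beta Y_0\rangle=1+O(\delta).$$
The Taylor series of $\tanh$ converges here, since $|\beta Y_0|\le3/2<\pi/2$. For $j\ge2$, Newman's inequality and $|Y_0|\le1$ give
$$0\le\langle Y_0^{2j+1}\sigma_y\rangle\le(2j+1)\langle Y_0^4\rangle H(y)\le3(2j+1)\tau^2H(y).$$
For the cubic term, Lemma 1(e) gives
$$\langle Y_0^3\sigma_y\rangle=3\tau H(y)-2(H^3*G)(y)+O\big((W*G)(y)\big),\qquad W=H\cdot(Q*H^2).$$
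By Young's inequality and Lemma 2(iv), $\|W\|_1\le C\|H\|_{5/2}^5\le C\delta^2$.

Put $\Sigma=\frac23\beta^3H^3$, $\bar\Sigma=\sum\Sigma$ and $\lambda=\beta-\beta^3\tau+\bar\Sigma$. We have shown that
$$G=\alpha1_0+\lambda H+(\Sigma-\bar\Sigma J)*G+\mathcal R,\tag{8}$$
where $|\mathcal R|\le W'*G$ for some $W'\geq0$ with $\|W'\|_1\le C\delta^2$. Summing (8) and dividing by $\chi$ gives $\lambda=1+O(\delta^2)$.

**Comparison with a random walk.** This step follows the scheme of [BFS]. Let $z=1-\delta^2$ and $\Gamma=\sum_{j\ge1}z^{j-1}J^{*j}$ on the torus. By (6) with $\chi=\delta^{-2}$, we have $\|\Gamma\|_2\le C$. By (1) and $\Gamma=J+zJ*\Gamma$, we have $\|\Gamma\|_\infty\le C\delta$.

Subtract $zH$ from (8) and convolve with $\Gamma$:
$$H-\Gamma=(\alpha-1)\Gamma+\Gamma*\big((\lambda-z)H+\mathcal R\big)+\Gamma*(\Sigma-\bar\Sigma J)*G.$$
The first two terms are $O(\delta^2)$ uniformly, because $\|\Gamma*G\|_\infty\le\|\Gamma\|_\infty+\beta\|\Gamma\|_2\|H\|_2\le C$. The third is bounded uniformly by
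$$\|H\|_2\Big(n^{-d}\sum_k\frac{|\hat\Sigma-\bar\Sigma\hat J|^2}{(1-z\hat J)^2}\Big)^{1/2}.\tag{9}$$

From $\|H\|_\infty\le C\delta$ and $\sum H^{5/2}\le C\delta$ we get $\bar\Sigma\le C\delta^{3/2}$ and $\|\Sigma\|_2\le C\delta^{9/4}$. Also $\|J\|_2\le C\gamma^{d/2}\le C\delta^{1/2}$. So the frequencies $|k|>\gamma$ contribute $O(\delta^2)$ to (9).

For $|k|\le\gamma$, Lemma 2(iv) with $p=3$ and $\theta=1/4$ gives
$$|\hat\Sigma-\bar\Sigma\hat J|\le\bar\Sigma(1-\hat J)+C\delta^2(L|k|)^{1/4},\qquad1-z\hat J\ge c\delta^2(1+L^2|k|^2).$$
The two terms contribute at most $C\bar\Sigma\gamma^{d/2}$ and $CL^{-d/2}$, and both are $O(\delta^2)$.

Thus $\|H-\Gamma\|_\infty\le C\delta^2$. Since $H$ and $\Gamma$ are bounded in $\ell^2$, also $\sum H^3=\sum\Gamma^3+O(\delta^2)$. The relation $\lambda=1+O(\delta^2)$ first gives $\beta_0=1+O(\delta)$, and then
$$\beta_0=1+(J*\Gamma)(0)-\tfrac23\sum_x\Gamma(x)^3+O(\delta^2).\tag{10}$$

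**Evaluation.** On $\mathbb Z^d$, Fourier inversion with (1), together with Hoeffding's inequality, gives the usual local limit bounds
$$J^{*j}(x)\le C\gamma^dj^{-d/2}e^{-c\gamma^2|x|^2/j},\qquad\Big|J^{*j}(x)-\frac{\gamma^de^{-\gamma^2|x|^2/(4\varsigma j)}}{(4\pi\varsigma j)^{d/2}}\Big|\le C\gamma^dj^{-d/2-1}.$$
The $\mathbb Z^d$ version of $\Gamma$ is therefore at most $C\delta^2e^{-c|x|/L}$ for $|x|\ge L/2$. So we may use that version in (10).

For $d=2$, these bounds give $(J*\Gamma)(0)=\frac{\gamma^2}{4\pi}\log\delta^{-2}+O(\gamma^2)$. The cubic sum is $O(\delta^2)$ by Lemma 2(iv).

For $d=3$, they give $(J*\Gamma)(0)=\sum_{j\ge2}J^{*j}(0)+O(\gamma^3\delta)$. Taking the geometric mean of the two error bounds and summing over $j$, we also get
$$\Gamma(x)=\frac{\gamma^2}{4\pi\varsigma|x|}\Big(1+O\Big(\frac1{\gamma|x|}+\frac{|x|}L\Big)\Big),\qquad\gamma^{-1}\le|x|\le L.$$
Hence $\sum\Gamma^3=\frac{\gamma^6}{16\pi^2}\log(\gamma L)+O(\gamma^6)$, where $\gamma L=\gamma^{-3}$. Substitute into (10). ∎

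**Lower bound in Theorem 1.** At $\beta=\beta_*-C\delta^2$, the susceptibility is at most $\delta^{-2}$ on every large torus. By Griffiths' inequality, the free state on $\mathbb Z^d$ has finite susceptibility. Hence $\beta\le\beta_c$ [ABF].

## 5. Two further estimates

Let $m(\beta,h)$ be the magnetisation on the torus.

**Lemma 4 (cubic damping).** If $\delta^2\le a\le c$, then $m(\beta_0+a,a^{3/2})\le C\sqrt a$.

*Proof.* First work at $\beta(t)$, where $\chi=1/t$. By (4), $\mathbb P(v,v'\in S)\le2m^2(m^2+G(v-v'))$. Summing Lemma 1(d) over $y$ then gives
$$\partial_hm\le\chi-m^2\chi^2\big(1-3\|Q\|_1-2m^2\chi\big).$$
At the field where $m^2\chi=1/8$, the right side is at most $\frac{15}{16}\chi$. By concavity,
$$m(\beta(t),h)\le\sqrt t+\tfrac{15}{16}h/t\qquad\text{for all }h\ge0.$$

Now let $\beta=\beta_0+a$, $h=a^{3/2}$ and $\bar m=m(\beta,h)$. GHS gives $\partial_\beta m\le m\,\partial_hm$. So $f(r)=m(\beta-r,h+r\bar m)$ satisfies $f'\ge(\bar m-f)\partial_hm$ and $f(0)=\bar m$. Hence $f\ge\bar m$.

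By Lemma 2(v), if $t$ is a large fixed multiple of $a$, then $\beta-\beta(t)\le\frac{31}{30}t$. Evaluating $f$ at $r=\beta-\beta(t)$ gives $\bar m\le\sqrt t+h/t+\frac{31}{32}\bar m$, which proves the claim. ∎

Write $G^\Lambda$ for the two-point function in $\Lambda$ with free boundary conditions.

**Lemma 5.** There is an integer $R$ with the following property. If $\beta\le\beta_0$, $\chi\ge2$, and $\Lambda$ contains the ball of radius $R\xi$ about $x$, then $\sum_yG^\Lambda_{xy}\ge\chi/2$.

*Proof.* We use the backbone expansion [A], in the following elementary form. If $K'$ is obtained from $K$ by deleting the edge $e=xv$, then
$$G[K]_{xy}=\frac{G[K']_{xy}+\tanh(K_e)\,G[K']_{vy}}{1+\tanh(K_e)\,G[K']_{xv}}.$$
Order the edges. Apply this identity repeatedly to the first remaining edge at the current vertex, stopping on reaching $y$. This gives $G[K]_{xy}=\sum_\omega\rho_K(\omega)$, summed over walks from $x$ that meet $y$ only at their end.

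The same rule assigns a weight to every walk. These weights have two properties.

* $\rho_K(\omega)=\zeta_K(\omega)\prod_{e\in\omega}\tanh K_e$, where $\zeta_K\geq0$ is non-increasing in $K$ by Griffiths' inequality.
* $\rho_K(\omega\circ\omega')=\rho_K(\omega)\rho_{K^\omega}(\omega')$, for some $K^\omega\le K$.

Let $K\le\beta J$. First-return loops at a vertex have total weight at most $\beta H(0)\le1/2$. So all walks from $u$ to $v$ together have weight at most $2G(v-u)$.

For $j\ge2$, let $\beta'\le\beta$ have susceptibility $\min(j,\chi)$. Lemma 2(v) gives $(\beta/\beta')^j\le C$. For walks of length $|\omega|\le j$, the first property and the concavity of $\tanh$ give $\rho_K(\omega)\le C\rho_{\beta'K/\beta}(\omega)$. By Lemma 2(iii) at $\beta'$,
$$\sum_{\omega_0=u,\ |\omega|\le j}\rho_K(\omega)\,|\omega_{|\omega|}-u|^3\le Cj^{5/2}\gamma^{-3}.\tag{11}$$

Now give probability $\rho_{\beta J}(\omega)/\chi$ to each walk from $x$ that visits its endpoint only once. Put
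$$T=|\omega|+1,\qquad S_j=\sum_{0\le i'-i\le j}|\omega_{i'}-\omega_i|^3.$$
Cutting the walk at one or two times, and using (11), gives $\mathbb ET\le4\chi$ and $\mathbb ES_j\le C\chi j^{5/2}\gamma^{-3}$.

We finish by chaining. Around any given time, choose nested time intervals of sizes $\min(2^k,T)$. By Jensen's inequality, the averages of $|\omega_i-x|$ over the intervals of index $k-1$ and $k$ differ by at most $C(4^{-k}S_{2^k})^{1/3}$. The event $T\le16\chi$ has probability at least $3/4$, and on it
$$\max_i|\omega_i-x|\le C\sum_{2\le2^k\le32\chi}(4^{-k}S_{2^k})^{1/3}.$$
The right side has expectation at most $C\xi$. So for large $R$ the walk stays in $\Lambda$ with probability at least $1/2$. Deleting the couplings not contained in $\Lambda$ can only increase the weights of these walks. ∎

## 6. Long-range order

We now prove the upper bound in Theorem 1. Define $\beta_0$ using $n=\lceil L\rceil$. Suppose, for a contradiction, that $(\beta_c-\beta_0)/\delta^2\to\infty$ along a sequence $\gamma\to0$.

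Choose $a$ with $\delta^2\ll a\ll\min(1,\beta_c-\beta_0)$ such that $\ell=1/(\gamma\sqrt a)$ is an integer. Then
$$\ell/n\to0,\qquad N:=a^2\ell^d\to\infty.$$
We will find a constant $A$ such that $\beta_c\le\beta_0+2Aa$ along a subsequence, which is the contradiction.

### Step 1. Two bounds on the energy

For fixed $\mu\ge1$, put $\beta_\mu=\beta(\mu a)=\beta_0-(\mu+o(1))a$. At this point $g\to0$. Write $G_\mu$ and $P_\mu$ for the torus functions at $\beta_\mu$.

Let $\Lambda$ be a box with free boundary conditions and sides of order $\ell$, embedded in the torus. Let $Z$ be its partition function, and put
$$u_x=\langle\sigma_x\rangle_{\beta,h},\qquad\mathcal E(\beta,h)=\sum_{x,y\in\Lambda}J(x-y)\langle\sigma_x\sigma_y\rangle_{\beta,h}=2\partial_\beta\log Z.$$
The following estimates are uniform in $\beta\in[\beta_\mu,\beta_0+2Aa]$ and $h\in[0,a^{3/2}]$, for fixed $A$ and $\mu$. By Lemma 4, $u\le C\sqrt a$.

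Use (4), then monotonicity in $\beta$, then Lemma 1(b):
$$\langle\sigma_x;\sigma_y\rangle_{\beta,h}\ge G^\Lambda_{\beta_\mu}(x,y)-\sum_vu_v^2\,G_\mu(x-v)G_\mu(v-y).\tag{12}$$
Sum this against $J(x-y)$. The last term contributes at most $B(\beta_\mu)\|u\|_2^2=o(a\ell^d)$. Lemma 1(a) gives $u\le\beta J*u+h$, and $\beta\to1$, so $\sum u\,(J*u)\ge\|u\|_2^2-o(a\ell^d)$. Hence
$$\mathcal E(\beta,h)-\mathcal E(\beta_\mu,0)\ge\|u\|_2^2-o(a\ell^d).\tag{13}$$

In the other direction, put $q=(\beta-\beta_\mu)/(\mu a)$. Lemma 1(a) gives the matrix inequality $G_\beta^\Lambda\le G^\Lambda_{\beta_\mu}+qP_\mu G_\beta^\Lambda$. Substitute this into itself once and sum against $J$. Since $(J*P_\mu*G_\mu)(0)=\mu a\,b(\beta_\mu)=o(a)$, we obtain
$$\mathcal E(\beta,0)-\mathcal E(\beta_\mu,0)\le q^2\sum_{x,y}\Pi_\mu(x-y)G^\Lambda_\beta(x,y)+o(a\ell^d),\tag{14}$$
where $\Pi_\mu=J*P_\mu*P_\mu$. This is a probability kernel, bounded by $\|P_\mu\|_2^2\le C\ell^{-d}$.

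Finally, let $\bar h=a^{3/2}N^{-1/2}$, and write $\bar u$ for $u$ at the field $\bar h$. Let $e_{xy}\ge0$ be the covariance at this field. Griffiths' inequality and GHS concavity give
$$G^\Lambda_\beta(x,y)\le\bar u_x\bar u_y+e_{xy},\qquad\sum_{x,y}e_{xy}\le\sum_x\bar u_x/\bar h=o(a\ell^{2d}).\tag{15}$$

### Step 2. The magnetisation is positive in the interior

Take $\Lambda=[-2R\ell,2R\ell]^d\cap\mathbb Z^d$ and $\mu=1$, so that $\xi=\ell$. At $\beta_1$, concavity gives $u\le h/a$. By (12) and Lemma 5,
$$\partial_h^2\log Z(\beta_1,h)\ge|\Lambda|\,(c/a-h^2/a^4).$$
So there are $c_1\in(0,1)$ and $c_2>0$, independent of $A$, such that for $h_1=c_1a^{3/2}$,
$$\log Z(\beta_1,h_1)-\log Z(\beta_1,0)\ge c_2a^2|\Lambda|.$$

Fix $A\ge\max(1,c_1^2/c_2)$. Put $\beta^+=\beta_0+Aa$ and $\Delta=\beta^+-\beta_1$, and define
$$F(\beta,h)=\log Z(\beta,h)-\tfrac\beta2\,\mathcal E(\beta_1,0).$$
Run along the segment from $(\beta_1,h_1)$ to $(\beta^+,0)$ in unit time. By (13), the derivative of $F$ is at least
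$$\frac\Delta2\|u\|_2^2-h_1\sum u-o(N)\ge-\frac{h_1^2|\Lambda|}{2\Delta}-o(N).$$
Since $\Delta\ge Aa$, it follows that
$$F(\beta^+,0)-F(\beta_1,0)\ge(c_2/2-o(1))\,a^2|\Lambda|.$$

On the other hand, by convexity, (14) and (15), this difference is at most $Ca|\Lambda|\max\bar u^2+o(N)$, with $\bar u$ taken at $\beta^+$. Hence $\max\bar u\ge c_3\sqrt a$ for some $c_3>0$.

Translate the cube so that its maximum point lies at a given $x$. Griffiths' inequality then shows that, for any box $\Lambda$ and any $\beta\ge\beta^+$,
$$\bar u_x\ge c_3\sqrt a\qquad\text{if }\Lambda\text{ contains the lattice points of }x+[-4R\ell,4R\ell]^d.\tag{16}$$

### Step 3. The limiting field has a single sign

Consider two boxes and their cores:
$$D_1=[0,10R)^d,\qquad D_1^\circ=[4R,6R)^d,$$
$$D_2=[0,20R)\times[0,10R)^{d-1},\qquad D_2^\circ=[4R,16R)\times[4R,6R)^{d-1}.$$
Let $D$ be either box and let $\Lambda=\ell D\cap\mathbb Z^d$.

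The function $\mathcal E(\beta,\bar h)-\mathcal E(\beta,0)$ is nonnegative. Its integral over $[\beta^+,\beta^++Aa]$ is at most $2\log(Z(\cdot,\bar h)/Z(\cdot,0))$ at the right endpoint. This is at most $C\bar h\sqrt a\,\ell^d=o(a^2\ell^d)$.

So we can choose one $\beta=\beta_0+\theta_\gamma a$, with $\theta_\gamma\in[A,2A]$, at which this function is $o(a\ell^d)$ for both boxes. Pass to a subsequence with $\theta_\gamma\to\theta$. By (13) and (14), for every fixed $\mu$,
$$\|\bar u\|_2^2\le\big(1+\theta/\mu+o(1)\big)^2\sum_{x,y}\Pi_\mu(x-y)G_\beta^\Lambda(x,y)+o(a\ell^d).\tag{17}$$

Sample $\sigma$ at zero field. On $D$ define
$$\phi_\gamma(x)=a^{-1/2}\sigma_{\lfloor\ell x\rfloor},\qquad U_\gamma(x)=a^{-1/2}\bar u_{\lfloor\ell x\rfloor}.$$
For a dyadic cube $I\subset D$, switch on the field $\bar h$ only on the part of $\Lambda$ corresponding to $I$, with fractional weights on boundary cells. Griffiths' inequality and spin symmetry give
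$$\Big\langle\exp\Big(\pm\sqrt N\int_I\phi_\gamma\Big)\Big\rangle\le\exp\Big(\sqrt N\int_IU_\gamma\Big).\tag{18}$$

Along a further subsequence, $U_\gamma\to U$ weak-$*$ in $L^\infty(D)$, and the variables $\int_I\phi_\gamma$ converge jointly in law, with all moments. Their limits are additive in $I$, and by (18) they are bounded in absolute value by $\int_IU$. They are therefore the integrals of a random function $\phi$ with $|\phi|\le U$. Extend $\phi$ and $U$ by zero outside $D$.

We claim that (17) becomes
$$\|U\|_{L^2}^2\le\Big(1+\frac\theta\mu\Big)^2\,\mathbb E\int\frac{|\hat\phi(k)|^2}{(1+|k|^2/\mu)^2}\,\frac{dk}{(2\pi)^d}.\tag{19}$$
Divide (17) by $a\ell^d$. The left side is handled by weak lower semicontinuity. On the right, split $\Pi_\mu$ at frequency $M/\ell$.

* **Low frequencies.** By (1) and Lemma 2(ii), $\hat\Pi_\mu(k/\ell)\to(1+|k|^2/\mu)^{-2}$ uniformly for $|k|\le M$. The rescaled low-frequency kernel therefore converges uniformly, as a Riemann sum. The positive measures $\langle\phi_\gamma(x)\phi_\gamma(y)\rangle\,dx\,dy$ converge weakly to $\mathbb E[\phi(x)\phi(y)]\,dx\,dy$. This produces the integral in (19) over $|k|\le M$.
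* **High frequencies.** This part has supremum at most $C\ell^{-d}$. Its $\ell^2$ norm is at most $\|P_\mu\|_2\sup_{|k|>M/\ell}|\hat P_\mu|\le(CM^{-2}+o(1))\ell^{-d/2}$. By (15), it contributes at most $CM^{-2}+o(1)$.

Letting $M\to\infty$ proves (19).

Now let $\mu\to\infty$ in (19). This gives $\mathbb E\|\phi\|_{L^2}^2\ge\|U\|_{L^2}^2$, so almost surely $|\phi|=U$. With this equality, (19) rearranges to
$$\mathbb E\int\mu\big[1-(1+|k|^2/\mu)^{-2}\big]|\hat\phi|^2\frac{dk}{(2\pi)^d}\le\mu\big[1-(1+\theta/\mu)^{-2}\big]\|U\|_{L^2}^2\le2\theta\|U\|_{L^2}^2.$$
By Fatou's lemma, $\mathbb E\|\nabla\phi\|_{L^2}^2\le\theta\|U\|_{L^2}^2<\infty$.

By (16), $|\phi|\ge c_3$ on $D^\circ$. The truncation of $\phi$ to $[-c_3,c_3]$ is thus a Sobolev function taking only two values on the connected box $D^\circ$, so it is constant there. Hence $\phi=U$ on all of $D^\circ$, or $\phi=-U$ on all of $D^\circ$.

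For $M_\gamma=\int_{D^\circ}\phi_\gamma$ we conclude that
$$M_\gamma^2\to m_D^2\ \text{ in }L^2,\qquad m_D=\int_{D^\circ}U>0.\tag{20}$$

### Step 4. Percolation

In the random-cluster representation [G], $M_\gamma=\sum_i\pm m_i$ with independent uniform signs. Here $m_1\ge m_2\ge\dots$ are the sizes of the intersections of the clusters with the core $\ell D^\circ$, divided by $\sqrt a\,\ell^d$.

Given the clusters, $M_\gamma^2$ has mean $\sum m_i^2$ and variance $4\sum_{i<j}m_i^2m_j^2$. So (20) implies that $\sum m_i^2\to m_D^2$ and $\sum m_i^4\to m_D^4$ in probability. Therefore
$$m_1\to m_D>0,\qquad m_2\to0\qquad\text{in probability, for both boxes.}\tag{21}$$

Attach independent Poisson clocks and uniform marks to the edges. In each finite $\Lambda$, use them to run the free random-cluster heat-bath dynamics from time $-\infty$. This is monotone coupling from the past [G, Chapter 8]. The configuration $\omega^\Lambda$ at time zero has the free law, depends only on the edges in $\Lambda$, and increases with $\Lambda$. The union of these configurations has the infinite-volume free law.

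Tile $\mathbb Z^d$ by translates $\Lambda_z$ of $\ell D_1\cap\mathbb Z^d$, indexed by $z\in\mathbb Z^d$. Let $\mathcal C_z$ be the cluster of $\omega^{\Lambda_z}$ with the largest intersection with the core, breaking ties by a fixed rule. Call a nearest-neighbour bond $zz'$ *good* if $\mathcal C_z$ and $\mathcal C_{z'}$ are connected in $\omega^{\Lambda_z\cup\Lambda_{z'}}$.

The core of the double box contains both small cores. By (21), with probability tending to one, both clusters have core mass at least $m_{D_1}/2$, and the double box has only one cluster of that mass. So a bond is good with probability tending to one.

Sets of bonds with no common endpoint are independent. Since $d\ge2$, the good bonds percolate for small $\gamma$ [LSS]. The free random-cluster measure then has an infinite cluster. Hence $\beta_c\le\beta\le\beta_0+2Aa$, contradicting the choice of $a$.

Thus $\beta_c\le\beta_0+C\delta^2$. Proposition 3 completes the proof of Theorem 1. ∎

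## 7. Proof of Theorem 2

**(a)** By Proposition 3, $\beta\le\beta_0+C\delta^2$. By Lemma 4,
$$\log\Big\langle\exp\Big(\delta^3\sum_x\sigma_x\Big)\Big\rangle\le\delta^3n^3\,m(\beta,\delta^3)\le C,$$
so $\chi(\beta)\le C\delta^{-2}$.

Lemma 1(a) gives $H_\beta\le H_{\beta_0}+C\delta^2H_{\beta_0}*H_\beta$. By Young's inequality, $\|H_\beta\|_p\le C\|H_{\beta_0}\|_p$. Lemma 2(iv) now shows that the covariance kernel of $X_\gamma$, which is $\delta^{-2}J*H_\beta$ in lattice coordinates, is bounded in $L^p$ on the continuous torus for every $p<3$.

Let $\varphi$ be bounded with compact support, and put $\varphi_x^\lambda=\lambda^{-3}\varphi((\cdot-x)/\lambda)$. Young's and Newman's inequalities give, for every integer $j\ge1$ and every $p\in[1,3)$,
$$\mathbb E|X_\gamma(\varphi_x^\lambda)|^{2j}\le C\lambda^{-3j/p},\qquad\mathbb E|X_\gamma(x)|^{2j}\le C\delta^{-3j/p}.$$
The second bound uses $(J*H_\beta)(0)\le\|J\|_{p/(p-1)}\|H_\beta\|_p$.

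Apply Kolmogorov's criterion to the first bound, and a union bound over sites to the second. For every $\bar\eta<-1/2$, the norms $\|X_\gamma\|_{\mathscr C^{\bar\eta}}$ then have bounded moments, and
$$\delta^{-\bar\eta}\|X_\gamma\|_\infty\to0\quad\text{in probability}.\tag{22}$$
Compact embedding gives tightness.

**(b)** We quote two results, which are used only here.

*Convergence of the dynamics* [GMW, Theorem 2.3]. Let $\mathfrak K$ be smooth, radial and $[0,1]$-valued, with $\mathfrak K(0)=0$. There is a constant $\mathfrak C_\gamma$ such that the following holds at $\beta=1+\gamma^6(\mathfrak C_\gamma+A)$. Let $-4/7<\eta<\bar\eta<-1/2$. Suppose the initial fields are bounded in the lattice version of $\mathscr C^{\bar\eta}$, and converge in the lattice version of $\mathscr C^\eta$ to $X^0\in\mathscr C^{\bar\eta}$. Then the Glauber field, with time sped up by $\gamma^{-6}$, converges in law in the Skorokhod space of distribution-valued paths. Its limit is the renormalised solution of
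$$\partial_tX=\Delta X-\tfrac13X^3+AX+\sqrt2\,\dot W,\qquad X(0)=X^0,\tag{23}$$
where $\dot W$ is space-time white noise.

Up to a bounded term, their $\mathfrak C_\gamma$ is the usual $\Phi^4_3$ counterterm: the tadpole minus the sunset diagram of the linearised dynamics. In static form these are the two diagrams in (10), so $1+\gamma^6\mathfrak C_\gamma=\beta_*+O(\gamma^6)$. We take this description of $\mathfrak C_\gamma$ from [GMW] and do not rederive it.

*Uniqueness* [HM, HS]. Equation (23) has a unique invariant probability measure, the $\Phi^4_3$ measure.

We now argue as in [HI]. By (a), the Gibbs laws are tight. Let $\nu$ be a subsequential limit. By Skorokhod's representation, we may assume that $X_\gamma\to X^0\sim\nu$ almost surely in $\mathscr C^{\bar\eta}$, and that (22) holds almost surely.

The lattice norms use Riemann sums at scales $\lambda\ge\varepsilon/\gamma\asymp\delta$, and are controlled by the supremum below that scale. A Riemann sum differs from $X_\gamma(\varphi_x^\lambda)$ by at most $C(\varepsilon/\lambda)\|X_\gamma\|_\infty$. By (22), this is $o(\lambda^{\bar\eta})$ uniformly in $\lambda\ge\varepsilon/\gamma$. So the hypotheses on the initial data hold almost surely.

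By dominated convergence, the stationary Glauber processes converge to the solution of (23) with initial law $\nu$. This limit is continuous in time, so the fixed-time marginals converge, and each of them equals $\nu$. Thus $\nu$ is invariant, and by uniqueness it is the $\Phi^4_3$ measure. ∎
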